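\documentclass[11pt]{amsart}
\usepackage[paper=a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[bookmarks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
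\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Fano manifolds without monotone Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every complex dimension at least $15$, we construct a smooth Fano variety that contains no monotone Lagrangian torus. The obstruction comes from comparing an arbitrary monotone torus in a toric Fano manifold with the monotone toric fiber. We show that Floer complexes give algebraic correspondences between the level sets of the two disk potentials, and that these correspondences match the holomorphic volume forms. This imposes dimension and integrality conditions on the polytopes obtained by tropicalizing a disk potential.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Monotone Lagrangian tori connect the symplectic topology of a Fano manifold with its mirror. The Maslov index two holomorphic disks bounded by such a torus $L$ are counted by a Laurent polynomial $W_L$, the disk potential. Tonkonog \cite{Ton18} proved that the period of $W_L$ is the quantum period of the ambient manifold. He observed that this reduces the conjectural existence of Laurent polynomial mirrors to the problem of finding a monotone torus in each Fano manifold; see also \cite[Section 1.1]{CKKP25}.

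The main source of monotone tori is toric degeneration. A Newton--Okounkov body with finitely generated semigroup gives a toric degeneration and an integrable system \cite{And13, HK15}, and for suitable anticanonical degenerations one fiber is monotone \cite{GM22, CKKP25}. Using cluster algebras, Cho--Kim--Kim--Park obtained in this way infinitely many distinct tori in most complete flag varieties \cite{CKKP25} and in simply laced partial flag varieties of infinite cluster type \cite{CKKP26}. For $\PP^2$, Adaloglou--Hauber \cite{AH26} have announced that the tori of Vianna \cite{Via16}, which come from toric degenerations, are the only ones. In higher dimensions, little is known about a monotone torus that is not given by such a construction.

This leaves a basic question: does every Fano manifold contain a monotone Lagrangian torus? The purpose of this paper is to show that the answer is no. A Fano manifold always carries a K\"ahler form in its first Chern class. By Moser's theorem, the choice of this form is irrelevant.

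Let $h_1,h_2,h_3$ be the hyperplane classes on $(\PP^4)^3$. Consider the toric $\PP^2\times\PP^2$-bundle over $(\PP^4)^3$ whose fiber coordinates $a_p$ and $b_p$ have degrees $H_a-2h_p$ and $H_b+h_p$ for $p=1,2,3$, where $H_a,H_b$ are relative hyperplane classes. It contains the hypersurface
\begin{equation}\label{equ_X}
a_1b_1^2+a_2b_2^2+a_3b_3^2=0 .
\end{equation}

\begin{thmx}[Theorem~\ref{thm_main}]\label{thmA}
The hypersurface \eqref{equ_X} is a Fano manifold of dimension $15$ that contains no monotone Lagrangian torus. Neither does its product with any projective space. In particular, there are Fano manifolds without monotone Lagrangian tori in every complex dimension at least $15$.
\end{thmx}

\begin{remark}
The hypersurface \eqref{equ_X} is rational and has a torus action of complexity one, whereas every toric Fano manifold has a monotone fiber. We do not claim that $15$ is the least possible dimension. We also do not claim that \eqref{equ_X} has no Laurent polynomial mirror. The proof makes no use of quantum periods.
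\end{remark}

A monotone torus in \eqref{equ_X} would lift to one in the ambient toric manifold. We therefore study arbitrary monotone tori $L$ in a toric Fano manifold $Z$. Write $W_L=\sum n_\beta z^\beta$ with $\beta\in H_2(Z,L;\Z)$. For $c\in H^2(Z;\Z)$, set
\begin{equation}\label{equ_Delta}
\Delta_L(c)\coloneqq\{\xi\in H^2(Z,L;\R)\mid \xi\mapsto c,\ \ \xi(\beta)\geq0\text{ whenever }n_\beta\neq0\}.
\end{equation}
Its \emph{lattice points} are its elements in $H^2(Z,L;\Z)$. For the monotone toric fiber $K$, the set $\Delta_K(c)$ is the usual polytope of the divisor class $c$. In general, $\Delta_L(c)$ takes the place of a Newton--Okounkov polytope when no degeneration is available.

\begin{thmx}[Theorem~\ref{thm_polytope}]\label{thmB}
Let $L$ be a monotone Lagrangian torus in a toric Fano manifold $Z$ of dimension at least two, and let $c\in H^2(Z;\Z)$. Then $\Delta_L(c)$ and $\Delta_K(c)$ have the same dimension. If they are points, then one is a lattice point if and only if the other is.
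\end{thmx}

For the class of \eqref{equ_X}, the polytope is two dimensional. The three monomials of the equation give three lattice points in it, and Theorem~\ref{thmB} shows that they are pairwise incongruent modulo $2$. For a torus lifted from the hypersurface, they must also lie on a line. This is impossible.

We deduce Theorem~\ref{thmB} from a relation between the potentials themselves. A character $q$ of $H_2(Z;\Z)$ specializes $W_L$ to a Laurent polynomial $W_{L,q}$. Its smooth level sets carry the volume form $\varpi_L=\Omega/dW_{L,q}$, where $\Omega$ is the logarithmic volume form of the algebraic torus.

\begin{thmx}[Theorem~\ref{thm_corr}]\label{thmC}
Let $L$ and $K$ be as above. For every $q$, the Newton polytope of $W_{L,q}$ contains the origin in its interior. For general $(q,t)$, there are two algebraic vector bundles on $W_{L,q}^{-1}(t)\times W_{K,q}^{-1}(t)$, varying algebraically with $(q,t)$, whose Chern characters act as correspondences sending $\varpi_K$ to $\pm\varpi_L$ and $\varpi_L$ to $\pm\varpi_K$, respectively.
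\end{thmx}

Two features of Theorem~\ref{thmC} matter. The bundles are defined over the parameter space itself, without passing to a cover, and the constants are exactly $\pm1$. If the integrality statement in Theorem~\ref{thmB} failed, then a degeneration of $q$ would produce an endomorphism of the topological K-theory of a projective manifold with eigenvalue $\pm1/l$ for some integer $l>1$.

The bundles are cokernels of Floer differentials. That the Floer complex is a matrix factorization goes back to Oh \cite{Oh93}, and it is the basis of the mirror functor of Cho--Hong--Lau \cite{CHL19}. We compute its Chern character, in the sense of \cite{KL03, PV12}, by a version of the Cardy relation of Abouzaid \cite{Abo10}. We do not know that $W_L$ has any critical point, so an identity in Jacobian rings would not suffice. We prove a circle-equivariant identity that is global on the algebraic tori. Following Fukaya \cite{Fuk06}, we view moduli spaces as chains of boundary loops. We then replace each loop by its average in the torus, after which all bubbles of Maslov index greater than two have codimension at least two. Holomorphic annuli are treated as closed orbits of the Floer flow, as holomorphic tori are in \cite{Lee05}. The analytic inputs are the usual transversality, compactness, gluing and orientation theorems for simple curves in the monotone setting \cite{FHS95, BC07, FOOO09, MS12}. No virtual technique is used.

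\section{Disk potentials and volume forms}\label{sec_prelim}

This section sets up the notation for disk potentials and records the facts about logarithmic forms that we need.

\subsection{Disk potentials}

Let $(Z,\omega)$ be a Fano manifold of complex dimension $n\geq2$. A Lagrangian torus $L$ is \emph{monotone} if $\omega=\mu/2$ on $\Pi_L\coloneqq H_2(Z,L;\Z)$, where $\mu$ is the Maslov index. Since $Z$ is simply connected, $\Pi_L$ is generated by disks. We write $\bar\beta\in H_1(L;\Z)$ for the boundary of $\beta\in\Pi_L$.

Orient $L$ and give it the translation invariant spin structure. For $\mu(\beta)=2$ and a generic compatible almost complex structure $J$, the stable disks in class $\beta$ with one boundary marked point form a closed oriented topological $n$-manifold $\mathcal M_1(\beta)$. If $\bar\beta\neq0$, all of its elements are smooth disks. The degree $n_\beta$ of $\ev\colon\mathcal M_1(\beta)\to L$ does not depend on $J$, and $W_L\coloneqq\sum n_\beta z^\beta\in\Z[\Pi_L]$.

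Suppose that $Z$ is toric, with invariant divisors $D_1,\dots,D_m$ and monotone fiber $K$. By Cho--Oh \cite{CO06}, $W_K$ is the sum of the monomials of the basis of $\Pi_K$ dual to the $D_i$. Hence
\begin{equation}\label{equ_toricpolytope}
\Delta_K(c)=\Bigl\{\xi\in\R_{\geq0}^m\ \Big|\ \sum\xi_i[D_i]=c\Bigr\}.
\end{equation}

\subsection{Residues and correspondences}

\begin{lemma}\label{lem_residue}
Let $E$ be a function field of dimension $N$ over $\C$, let $w$ be a composite of $r$ divisorial valuations, and let $y_1,\dots,y_N\in E^*$. If the iterated residue of $d\log y_1\wedge\dots\wedge d\log y_N$ along $w$ is nonzero, then the $w(y_i)$ generate a group of rank $r$, and
$$
w\Bigl(\sum c_\nu y^\nu\Bigr)=\min\{w(y^\nu)\mid c_\nu\neq0\}
$$
for every nonzero Laurent polynomial $\sum c_\nu y^\nu$ over $\C$.
\end{lemma}

\begin{proof}
After a change of variables in $\mathrm{GL}(N,\Z)$, we have $w(y_i)=0$ for $i>r$. The residue is then $\pm\det(w(y_1),\dots,w(y_r))$ times the product of the $d\log$ of the residue classes of $y_{r+1},\dots,y_N$. So the determinant is nonzero and these residue classes are algebraically independent. The terms of least value in a Laurent polynomial therefore cannot cancel.
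\end{proof}

For a finite extension of function fields and a logarithmic form, we use the formula $\Res_v\circ\Tr=\sum_{w\mid v}\Tr\circ\Res_w$. By iteration, it holds for composite valuations.

Put $d\coloneqq n-1$. A $d$-form on a smooth variety of dimension $d$ is \emph{of the first kind} if it is regular on a smooth projective compactification. For a Laurent polynomial $f(x_1,\dots,x_n)$, set $\Omega=\bigwedge d\log x_i$ and $\varpi_f=\Omega/df$.

\begin{lemma}\label{lem_firstkind}
If the Newton polytope of $f$ contains the origin in its interior, then $\varpi_f$ is of the first kind on $f^{-1}(t)$ for all but finitely many $t$.
\end{lemma}

\begin{proof}
Compactify the torus smoothly so that $f$ becomes a morphism to $\PP^1$. By Lemma~\ref{lem_residue}, each pole of $\Omega$ is a pole of $f$. Hence $\Omega/df$ is regular on every smooth fiber over $\C$.
\end{proof}

Let $Y,Y'$ be smooth quasi-projective varieties of dimension $d$ over a field of characteristic zero, possibly disconnected. For $V\in\mathrm K_0(Y\times Y')$, write $\ch_d(V)=\sum c_j[C_j]$ in the rational Chow group. For a form $\varpi'$ of the first kind on $Y'$, define
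\begin{equation}\label{equ_action}
V(\varpi')\coloneqq\sum c_j\Tr_{C_j/Y}(\varpi'|_{C_j}),
\end{equation}
where the sum is over the $C_j$ that are generically finite over $Y$. This is the action on $H^{d,0}$ of the closure of the cycle in a product of smooth compactifications. Thus $V(\varpi')$ is of the first kind and does not depend on the choice of the cycle.

\section{Fano hypersurfaces without monotone Lagrangian tori}\label{sec_example}

In this section we state the comparison theorem for polytopes and derive Theorem~\ref{thmA} from it. The comparison theorem is proved in Sections~\ref{sec_cardy}--\ref{sec_special}.

\begin{theorem}[Theorem~\ref{thmB}]\label{thm_polytope}
Let $Z$ be a toric Fano manifold of dimension at least two, $K$ its monotone fiber, and $L$ any monotone Lagrangian torus in $Z$. For every $c\in H^2(Z;\Z)$, the following hold.
\begin{enumerate}
\item $\dim\Delta_L(c)=\dim\Delta_K(c)$.
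\item If this dimension is zero, then $\Delta_L(c)$ is a lattice point if and only if $\Delta_K(c)$ is.
\end{enumerate}
\end{theorem}

\subsection{Construction of the hypersurface}

Fix $k\geq0$. In the rest of this section, $Z$ is the product of $\PP^k$ with the toric bundle of the introduction, and $X\subset Z$ is defined by \eqref{equ_X}. Set
$$
A_p\coloneqq H_a-2h_p,\qquad B_p\coloneqq H_b+h_p,\qquad\theta\coloneqq[X]=H_a+2H_b=A_p+2B_p .
$$

\begin{lemma}\label{lem_example}
The following hold.
\begin{enumerate}
\item $X$ is smooth, and $c_1(Z)$ and $c_1(Z)-\theta$ are ample. In particular, $X$ is Fano.
\item $\Delta_K(A_p)$ and $\Delta_K(B_p)$ are lattice points, and $\dim\Delta_K(\theta)=2$.
\item For $p\neq p'$, the class $(A_p+A_{p'})/2$ is integral, and $\Delta_K((A_p+A_{p'})/2)$ is a single point that is not a lattice point.
\end{enumerate}
\end{lemma}

\begin{proof}
The partial derivatives $b_p^2$ of the equation have no common zero, so $X$ is smooth. For ampleness we may take $k=0$. With $h=h_1+h_2+h_3$,
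$$
c_1(Z)=3H_a+3H_b+4h,\qquad c_1(Z)-\theta=2H_a+H_b+4h .
$$
Each invariant curve lies in a fiber or in one of the nine invariant sections. On such a section, $H_a=2h_i$ and $H_b=-h_j$ for some $i,j$. Both classes are therefore positive on all invariant curves.

Let $c=rH_a+sH_b+\sum e_ph_p$, and take a point of \eqref{equ_toricpolytope}. Denote its coordinates at $a_p$ and $b_p$ by $\xi_p$ and $\eta_p$, and the sum of its coordinates at the $p$-th factor $\PP^4$ by $\nu_p$. The coordinates at $\PP^k$ vanish, and the remaining conditions are
$$
\sum\xi_p=r,\qquad\sum\eta_p=s,\qquad \eta_p-2\xi_p+\nu_p=e_p .
$$
All classes in (2) and (3) satisfy $\sum e_p=s-2r$, which forces $\nu=0$. For $A_p$ and $(A_p+A_{p'})/2=H_a-h_p-h_{p'}$ we get $\eta=0$ and $\xi=-e/2$. For $B_p$ we get $\xi=0$ and $\eta=e$. For $\theta$ we get the triangle $\eta=2\xi$, $\sum\xi_p=1$.
\end{proof}

\subsection{The normal bundle along a monotone torus}

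We want to lift a torus in $X$ to a circle bundle in $Z$. For the lift to be a torus, the circle bundle must be trivial.

\begin{lemma}\label{lem_conic}
Let $L$ be a monotone torus in a Fano manifold $M$ of dimension $n\geq3$. Let $C\in H_2(M;\Z)$ satisfy $c_1(C)=2$, and suppose that the genus zero Gromov--Witten invariant $\langle\mathrm{pt}\rangle_C$ is nonzero. If $\sum_ie_ie_i'=0$ in $H^4(M;\Q)$ with $e_i,e_i'\in H^2(M;\Q)$, then
$\sum_i\bigl(e_i(C)e_i'+e_i'(C)e_i\bigr)$ restricts to zero on $L$.
\end{lemma}

\begin{proof}
Fix a generic $J$ and write $L=\R^n/\Z^n$. If a stable disk $u$ has null-homotopic boundary, then it closes up to a well-defined class in $\pi_2(M)$, because $\pi_2(L)=0$. Lift its boundary to $\R^n$ and take the maximum of each coordinate. This defines a point $m(u)\in L$. The map $m$ is continuous in the Gromov topology and locally Lipschitz on smooth families. Its values on the stable disks of Maslov index two with null-homotopic boundary form a compact set $\Sigma$. These disks depend on at most $n-1$ parameters, so $\Sigma$ has measure zero.

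Consider the unmarked stable disks that close up to $C$. Since $n\geq3$, every nonconstant disk covers a simple one, and geometrically distinct simple disks of Maslov index two have transverse evaluation maps; see \cite{Laz11} and \cite[Section 3]{BC07}. The map $m$ sends to $\Sigma$ every configuration with a multiple cover, a repeated disk, or a sphere of Chern number one. Over $L\setminus\Sigma$, we thus have a proper map from an oriented $(n+1)$-manifold with boundary. The boundary has total degree zero, and it consists of
\begin{enumerate}
\item spheres in class $C$ attached to a constant disk,
\item two disks of Maslov index two joined at a boundary node, with $\bar\beta_1=\bar\beta_2=0$,
\item two such disks with $\bar\beta_1=-\bar\beta_2\neq0$.
\end{enumerate}
Part (1) has degree $\pm\langle\mathrm{pt}\rangle_C$. For part (2), extend $m$ to $\mathcal M_1(\beta_1)\times\mathcal M_1(\beta_2)$ by translating the second boundary loop so that the marked points agree. The contribution of $(\beta_1,\beta_2)$ is a multiple of the degree of $(\ev_1-\ev_2,m)$ as a map to $L\times L$. This map is homotopic to $(m(u_1)-m(u_2),m(u_1))$, which is not surjective. Hence part (2) has degree zero.

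Part (3) is a closed manifold $\mathcal N$, on which $m$ is homotopic to the evaluation $\ev$ at the node. So $\ev\colon\mathcal N\to L$ has nonzero degree, and $\ev^*$ is injective on rational cohomology. Contracting the boundary loops linearly to the node gives a map $\phi\colon\mathcal N\times S^2\to M$. For $e\in H^2(M;\Q)$, we have $\phi^*e=\ev^*(e|_L)+e(C)\sigma$, where $\sigma$ generates $H^2(S^2)$. The lemma follows by taking the coefficient of $\sigma$ in $\phi^*\sum e_ie_i'=0$.
\end{proof}

\begin{lemma}\label{lem_trivial}
If $L\subset X$ is a monotone Lagrangian torus, then $\theta|_L=0$.
\end{lemma}

\begin{proof}
On $X$, the maps $(a_p)$ and $(b_p^2)$ form a complex $\mathcal O\to\bigoplus\mathcal O(A_p)\to\mathcal O(\theta)$ whose only cohomology is a line bundle. Its second Chern class vanishes. With $A=A_1+A_2+A_3$, this reads
$$
A_1A_2+A_1A_3+A_2A_3-\theta A+\theta^2=0\quad\text{in }H^4(X).
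$$
Forgetting $a$ fibers $X$ in lines, on which every $A_p$ and $\theta$ have degree $1$. Forgetting $b$ fibers $X$ in conics, on which $A_p$ has degree $0$ and $\theta$ has degree $4$. In both cases the fiber is the only stable curve of its class through a general point, and it has trivial normal bundle. So $c_1(C)=2$ and $\langle\mathrm{pt}\rangle_C=1$. By Lemma~\ref{lem_conic}, both $A-\theta$ and $2\theta-A$ vanish on $L$. Hence so does $\theta$, as $H^2(L;\Z)$ is torsion free.
\end{proof}

\subsection{Lifting to the toric manifold}

The next proposition is a form of the circle bundle construction of Biran--Cieliebak \cite{BC01}. For the disk potentials of such lifts, see also \cite{Ton18, OQL26}. We give a proof because $\theta$ is not proportional to $c_1(Z)$.

\begin{proposition}\label{prop_lift}
If $X$ contains a monotone Lagrangian torus, then there exist a monotone Lagrangian torus $\widetilde L\subset Z$, a class $\beta_0\in\Pi_{\widetilde L}$, and a point $\xi_X\in\Delta_{\widetilde L}(\theta)$ such that
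$$
\xi_X(\beta_0)=1,\qquad\xi_X(\beta)=0\ \text{ for all }\beta\neq\beta_0\text{ with }n_\beta\neq0 .
$$
\end{proposition}

\begin{proof}
Let $L\subset(X,\omega_X)$ be the torus, and let $\pi\colon N\to X$ be the normal bundle. The form $\kappa=\omega|_X-\omega_X$ represents $c_1(N)$. Choose a Hermitian metric on $N$ whose connection form $\alpha$, normalized to have period one, satisfies $d\alpha=-\pi^*\kappa$. For a small rational $\delta>0$, put
$$
\rho(v)\coloneqq-1+(1+\delta)\frac{|v|^2}{1+|v|^2},\qquad
\omega_N\coloneqq\pi^*\omega_X+d(\rho\alpha)=\pi^*\omega_X-\rho\,\pi^*\kappa+d\rho\wedge\alpha .
$$
This form extends to a K\"ahler form on $E=\PP(N\oplus\mathcal O)=N\cup X_\infty$.

Regard $E$ as the exceptional divisor of the blow-up of $Z\times\PP^1$ along $X\times\{0\}$. The class $c_1(Z)-(1+\delta)[E]$ restricts to $[\omega_N]$ on $E$. On the other component of the central fiber it restricts to $c_1(Z)-(1+\delta)\theta$, which is ample by Lemma~\ref{lem_example}. After adding a class from $\PP^1$, it is therefore represented by a K\"ahler form. By Moser's argument for the pair $(E,X_\infty)$, the restriction of this form to $E$ is equivalent to $\omega_N$. Parallel transport to a nearby fiber now gives a symplectic embedding of $(\{\rho\leq\delta/2\},\omega_N)$ into $(Z,\omega)$. Its zero section is dual to $\theta$.

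Let $\widetilde L\coloneqq\pi^{-1}(L)\cap\{\rho=0\}$. It is Lagrangian, and it is a torus by Lemma~\ref{lem_trivial}. The group $\Pi_{\widetilde L}$ is generated by $H_2(Z)$, the fiber disk $\beta_0$, and lifts to $\{\rho=0\}$ of disks in $(X,L)$. The fiber disk has area $1$ and Maslov index $2$, and the lifts have the same area and index as in $X$. Hence $\widetilde L$ is monotone.

Let $\xi_X$ be the intersection number with the zero section. Choose a compatible $J$ on $Z$ that is the complex structure of $N$ near $\{\rho\leq0\}$. If $n_\beta\neq0$, then Gromov compactness gives a $J$-holomorphic stable disk in class $\beta$. It has area $1$, so it has exactly one nonconstant component $u$. This component meets $\widetilde L$ and hence does not lie in the zero section. Thus $\xi_X(\beta)\geq0$. Let $\omega_0$ be the form equal to $\pi^*\omega_X$ on $\{\rho\leq0\}$ and to $\omega$ elsewhere. It is nonnegative on $J$-complex lines. Stokes' theorem for $\min(\rho,0)\alpha$, extended by zero, gives
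$$
0\leq\int u^*\omega_0=1-\xi_X(\beta).
$$
If $\xi_X(\beta)=1$, then $u$ lies in $\{\rho\leq0\}$ and $\pi\circ u$ is constant, so $\beta=\beta_0$.
\end{proof}

\begin{theorem}[Theorem~\ref{thmA}]\label{thm_main}
The Fano manifold $X$, of dimension $15+k$, contains no monotone Lagrangian torus.
\end{theorem}

\begin{proof}[Proof, assuming Theorem~\ref{thm_polytope}]
Suppose that it contains one. Take $\widetilde L,\beta_0,\xi_X$ from Proposition~\ref{prop_lift}, and write $\Delta=\Delta_{\widetilde L}$. By Theorem~\ref{thm_polytope} and Lemma~\ref{lem_example}, we have $\dim\Delta(\theta)=2$, and $\Delta(A_p)=\{\hat A_p\}$ and $\Delta(B_p)=\{\hat B_p\}$ are lattice points. For $p\neq p'$, the only point of $\Delta((A_p+A_{p'})/2)$ is $(\hat A_p+\hat A_{p'})/2$, and it is not a lattice point. Therefore the lattice points
$$
\theta_p\coloneqq\hat A_p+2\hat B_p\in\Delta(\theta),\qquad p=1,2,3,
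$$
are pairwise incongruent modulo $2$. Among any three lattice points on a line, two are congruent modulo $2$. So the $\theta_p$ span the affine plane containing $\Delta(\theta)$.

Let $\xi$ be one of the $\hat A_p$ or $\hat B_p$, and let $c$ be its class. Put $r=\xi(\beta_0)$ if $n_{\beta_0}\neq0$, and $r=1$ otherwise. Then $r\geq0$, and $\xi-r\xi_X$ is nonnegative on all $\beta$ with $n_\beta\neq0$. It follows that
$$
\xi-r\xi_X+r\Delta(\theta)\subseteq\Delta(c).
$$
Since $\Delta(c)$ is a point, $r=0$. Hence $n_{\beta_0}\neq0$ and $\xi(\beta_0)=0$. Evaluation on $\beta_0$ thus vanishes at each $\theta_p$, and so on all of $\Delta(\theta)$. This contradicts $\xi_X(\beta_0)=1$.
\end{proof}

\section{A Cardy formula for monotone Lagrangian tori}\label{sec_cardy}

This section contains the Floer theory needed for Theorem~\ref{thm_polytope}. From now on, $Z$ is an arbitrary toric Fano manifold of dimension $n\geq2$.

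\subsection{Statement of the formula}

Fix two finite collections $\mathcal L_0,\mathcal L_1$ of monotone tori such that each $L_0\in\mathcal L_0$ is transverse to each $L_1\in\mathcal L_1$. For each member $L$, put $\T_L\coloneqq H_1(L;\R)/H_1(L;\Z)$. Choose a smooth map $L\to\T_L$ that induces the identity on $H_1$ and sends all these intersection points to $0$.

For a pair $(L_0,L_1)$, set
$$
\Pi\coloneqq(\Pi_{L_0}\oplus\Pi_{L_1})/\{(C,-C)\mid C\in H_2(Z;\Z)\}.
$$
An annulus with boundary on $L_0$ and $L_1$ has a class $\beta\in\Pi$, obtained by cutting along its core and capping the two halves with the same disk. Its oriented boundary is $\bar\beta=(\bar\beta^0,\bar\beta^1)\in H_1(L_0)\oplus H_1(L_1)$. We join the points of $L_0\cap L_1$ to one of them by reference strips whose sides map to null-homotopic loops in $\T_{L_0}$ and $\T_{L_1}$. Then every strip also has a class $\beta\in\Pi$, and $\bar\beta$ is the class of the image of its boundary.

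The Floer complex is the free $\Z/2$-graded $\Z[\Pi]$-module on $L_0\cap L_1$. Its differential $D$ counts strips of index one with weights $\pm z^\beta$. By \cite{Oh93} (see \cite{CHL19} for signs and coefficients),
\begin{equation}\label{equ_MF}
D^2=W_{L_0}-W_{L_1}.
\end{equation}
Put $dz^\beta=z^\beta\bar\beta$, where the $\bar\beta$ are multiplied in the exterior algebra. Identifying the top exterior power with $\Z$, we obtain the supertrace
$$
\Theta\coloneqq\str(dD)^{2n}\in\Z[\Pi].
$$

For $\hbar\in\C$, we call a function $\lambda\colon\Pi_L\to\C$ an \emph{$\hbar$-solution} if
\begin{equation}\label{equ_solution}
\sum_\alpha n_\alpha\lambda(\beta+\alpha)\,\bar\alpha=\hbar\,\lambda(\beta)\,\bar\beta\quad\text{in }H_1(L;\C)\text{ for all }\beta\in\Pi_L.
\end{equation}

\begin{proposition}\label{prop_cardy}
There are linear maps $\lambda\mapsto\cl(\lambda)\in H^*(Z;\C)$, defined on the $\hbar$-solutions of each member of $\mathcal L_0$ and $\mathcal L_1$, with the following properties.
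\begin{enumerate}
\item $\int_Z\cl(\lambda)=\lambda(0)$.
\item Let $\lambda_0$ be an $\hbar$-solution for $L_0$ and $\lambda_1$ a $(-\hbar)$-solution for $L_1$. If the product $\lambda_0\lambda_1$ descends to $\Pi$, then its linear extension to $\Z[\Pi]$ satisfies
$$
(\lambda_0\lambda_1)(\Theta)=\pm(2n)!\int_Z\cl(\lambda_0)\cup\cl(\lambda_1),
$$
with a sign depending only on $n$.
\end{enumerate}
\end{proposition}

The class $\cl(\lambda_0)$ does not depend on $L_1$, and $\cl(\lambda_1)$ does not depend on $L_0$. This is what we will use. The proof occupies the rest of the section.

\subsection{Test chains}

We work in three settings. Each consists of a real torus $\T$, a group of classes $\beta$ with boundaries $\bar\beta\in H_1(\T)$, finitely many disk classes $\alpha$ with weights $n_\alpha$, and subtori $G_\beta\subseteq\T$.
\begin{enumerate}
\item[(a)] $\T=\T_L$, $\beta\in\Pi_L$, and $G_\beta$ is tangent to $\R\bar\beta$.
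\item[(b)] $\T=\T_{L_0}\times\T_{L_1}$, $\beta\in\Pi$, the $\alpha$ are the disk classes of both tori, and $G_\beta$ is tangent to $\R(\bar\beta^0,-\bar\beta^1)$.
\item[(c)] $\T$ and the $\alpha$ are as in (b), $\beta\in\Pi_{L_0}\oplus\Pi_{L_1}$, and $G_\beta$ is tangent to $\R\bar\beta^0\oplus\R\bar\beta^1$.
\end{enumerate}
Take $\lambda$ to be a solution in (a), and $\lambda=\lambda_0\lambda_1$ in (b) and (c). By \eqref{equ_solution}, in all three settings
\begin{equation}\label{equ_admissible}
\sum_\alpha n_\alpha\lambda(\beta+\alpha)\,\bar\alpha\in\operatorname{Lie}(G_\beta)\otimes\C .
\end{equation}

Let $\mathcal P(\T/G_\beta)$ be the complex of polyhedral chains with complex coefficients, regarded as currents. Let $s_\alpha$ be the operation that sweeps a chain along the linear loop of class $\bar\alpha$. It induces a map $\mathcal P(\T/G_{\beta+\alpha})\to\mathcal P(\T/G_\beta)$. Indeed, $G_\beta$ and $G_{\beta+\alpha}$ generate the same subtorus $G'$ together with this loop, and the map is a multiple of pushforward to $\T/G'$ followed by pullback. The $s_\alpha$ anticommute with each other and with $\partial$. On $\prod_\beta\mathcal P(\T/G_\beta)$, define
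$$
(\bw P)_\beta\coloneqq\sum_\alpha n_\alpha s_\alpha P_{\beta+\alpha},
$$
so that $(\partial-\bw)^2=0$. Integration of invariant forms gives a surjective quasi-isomorphism $I$ from $\mathcal P(\T/G_\beta)$ to $\bigwedge\operatorname{Lie}(\T/G_\beta)\otimes\C$, and $Is_\alpha=\bar\alpha\wedge I$.

\begin{lemma}\label{lem_test}
There is a family $P=(P_\beta)$ of sums of even dimensional chains with $\partial P=\bw P$ and $IP_\beta=\lambda(\beta)$. Any two such families differ by $(\partial-\bw)R$ for some $R$.
\end{lemma}

We call $P$ a \emph{test chain} for $\lambda$. Invariant forms of positive degree integrate to zero over it.

\begin{proof}
The kernel of $I$ is acyclic for $\partial$ and is preserved by $\bw$. It is then acyclic for $\partial-\bw$, since one can remove the lowest dimensional part of a cycle by a boundary and repeat. So $I$ is a surjective quasi-isomorphism for the twisted differentials as well. By \eqref{equ_admissible}, $\lambda$ is a cycle in the target.
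\end{proof}

\subsection{Moduli spaces and averages of boundary loops}

For a loop $\ell\colon\R/\Z\to\T$ of class $\gamma$, with lift $\tilde\ell$ to the universal cover, define
$$
\av(\ell)\coloneqq\int_0^1(\tilde\ell(s)-s\gamma)\,ds\in\T .
$$
This makes sense even if $\tilde\ell$ has jumps, and it is continuous under bounded convergence almost everywhere. We have three rules.
\begin{itemize}
\item Rotating the parameter by $s_0$ adds $s_0\gamma$.
\item Reversing the loop, or passing to a multiple cover, changes nothing.
\item Inserting a jump by a lattice vector $\gamma'$ at $s_0$ adds $(\tfrac12-s_0)\gamma'$.
\end{itemize}

Fix a generic $J_*$ on $Z$ and a generic $J_L$ for each torus. All almost complex structures below are compatible with $\omega$ and invariant under rotation of the domain. They equal $J_L$ along a boundary circle mapped to $L$. We call a map \emph{primitive} if it is constant or is not invariant under any nontrivial rotation. Consider the following spaces of parametrized maps.
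\begin{enumerate}
\item[(a)] $\mathcal D_\beta$ consists of the primitive holomorphic disks on $L$ in class $\beta$, for a structure that depends on the radius and equals $J_*$ near the center. It has dimension $n+\mu(\beta)$.
\item[(b)] For $\tau>0$, $\mathcal A^\tau_\beta$ consists of the primitive maps $u\colon\R/\Z\times[0,1]\to Z$ in class $\beta$ with $u(\cdot,i)\in L_i$ and $\tau^{-1}\partial_su+J_{\tau,t}\partial_tu=0$. It has dimension $\mu(\beta)$. For large $\tau$, we take $J_{\tau,t}$ to be the family defining $D$. For small $\tau$, it is glued from the two families in (a).
\item[(c)] $\mathcal A^0_\beta$ consists of the pairs of disks as in (a), on $L_0$ and $L_1$, whose centers have the same image. It has dimension $\mu(\beta)$.
\end{enumerate}
Averaging the boundary loops maps these spaces to $\T$. In case (a) we also record the image of the center, so that the target is $Z\times\T$. Disks are oriented by the spin structures \cite[Chapter 8]{FOOO09}. Annuli are oriented by degenerating their linearized operators to two disks.

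For generic data and generic $\tau$, these spaces are regular, and so is the union over all $\tau>0$. Indeed, for a nonconstant primitive map, the points where $\partial_su\neq0$ and $u(s,t)\neq u(s',t)$ for all $s'\neq s$ are dense. Otherwise the local argument of \cite[Section 4]{FHS95} gives $u(s+s_0,t)=u(s,t)$ on an open set, for a constant $s_0\neq0$, and then everywhere by unique continuation. Perturbations at these points give regularity, and transversality of the evaluation maps at the center and at a boundary point. Constant maps are regular because $L_0$ and $L_1$ are transverse. We also arrange that the intersection points are regular values of the maps $\ev\colon\mathcal M_1(\alpha)\to L$.

By a \emph{pseudochain} of dimension $k$, we mean a continuous map from an oriented $k$-manifold $C$ with boundary, smooth on the interior and on the boundary, whose limit set at infinity is covered by countably many smooth images of manifolds of dimension at most $k-2$. For a generic translate of a polyhedral chain $R$, intersection numbers are then defined and $C\cdot\partial R=\pm\partial C\cdot R$. Below, all chains are translated by one common generic vector. Intersection numbers in noncomplementary dimensions are zero. In case (a), $\mathcal D_\beta\cdot R$ means $\mathcal D_\beta\cdot(Q\times R)$ for a fixed even dimensional smooth cycle $Q$ of $Z$ in general position.

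\begin{lemma}\label{lem_moduli}
In each of the cases \textup{(a)}, \textup{(b)}, \textup{(c)}, the moduli spaces $C_\beta$ become pseudochains after a boundary is added. The number $C_\beta\cdot R$ depends only on the image of $R$ in $\T/G_\beta$. After multiplying all orientations by $(-1)^{\mu(\beta)/2}$ if necessary,
\begin{equation}\label{equ_stokes}
C_\beta\cdot\partial R=\sum_\alpha n_\alpha\,C_{\beta-\alpha}\cdot s_\alpha R .
\end{equation}
\end{lemma}

\begin{proof}
Consider a Gromov limit of elements of $C_\beta$. By the three rules, the limit of the averages depends only on the primitive map underlying the main component, and on the positions and classes of the disk bubbles. Compare the number of these parameters with $\dim C_\beta$. A tree of disks of Maslov index $\mu'\geq2$ lowers it by $\mu'-1$, and by $\mu'$ if its boundary class is zero. A sphere bubble, or a main component that is not primitive, lowers it by at least two, by monotonicity. If spheres form at a center, we keep a chain of simple $J_*$-spheres leading to the marked point or to the other disk. Such configurations again have codimension at least two, as in \cite[Chapter 6]{MS12}.

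The only remaining limits consist of a primitive main component and one disk of Maslov index two, of a class $\alpha$ with $\bar\alpha\neq0$. They form a transverse fiber product, which gluing attaches to $C_\beta$ as a boundary; see \cite[Section 4]{BC07}. Recording the main component and the position $s_0$ of the bubble maps this boundary properly to $C_{\beta-\alpha}\times S^1$. The degree is $n_\alpha$ up to a universal sign, when $s_0$ is measured in the boundary orientation of the domain \cite[Chapter 8]{FOOO09}. With this convention, the bubble adds $(\tfrac12-s_0)\bar\alpha$ to the average on either boundary circle. This proves \eqref{equ_stokes} up to a sign, which the stated change of orientations removes.

Rotation of the domain acts on $C_\beta$, and in case (c) the two disks rotate independently. The action covers the translations by $G_\beta$. Hence two affine lifts of a simplex in $\T/G_\beta$ have the same intersection number with $C_\beta$. For the same reason, a simplex with degenerate image in $\T/G_\beta$ generically misses $C_\beta$.
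\end{proof}

For a test chain $P$ for $\lambda$, set
$$
\langle C,\lambda\rangle\coloneqq\sum_\beta C_\beta\cdot P_\beta .
$$
Only classes of bounded Maslov index contribute, so the sum is finite by Gromov compactness. By Lemma~\ref{lem_test} and \eqref{equ_stokes}, it does not depend on $P$. Nor does it depend on the generic translation, since a translate of a test chain is a test chain and transverse intersection numbers are locally constant.

\subsection{Degenerations of annuli}

\begin{proof}[Proof of Proposition~\ref{prop_cardy}]
If $Q=\partial Q'$, then the boundary formula for the chains $Q'\times P_\beta$, together with $\partial P=\bw P$, gives $\langle\mathcal D,\lambda\rangle=0$. Thus $Q\mapsto\langle\mathcal D,\lambda\rangle$ defines a class $\cl(\lambda)\in H^*(Z;\C)$. For $Q=Z$, only the constant disks contribute, for dimension reasons. This proves (1).

We first compute the pairing at $\tau=0$. The product $P_0\times P_1$ of test chains for $\lambda_0$ and $\lambda_1$ is a test chain in setting (c). So $\langle\mathcal A^0,\lambda_0\lambda_1\rangle$ is the intersection number of the products of the two disk spaces with the diagonal of $Z\times Z$ times $P_0\times P_1$. As in the previous paragraph, we may replace the diagonal by a homologous sum of products of cycles. Hence
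\begin{equation}\label{equ_nodal}
\langle\mathcal A^0,\lambda_0\lambda_1\rangle=\pm\int_Z\cl(\lambda_0)\cup\cl(\lambda_1).
\end{equation}

Now let $P$ be a test chain in setting (b). Its image in setting (c) is again a test chain, so $P$ also computes \eqref{equ_nodal}. By gluing at the interior node, the spaces $\mathcal A^0$ form the boundary at $\tau=0$ of $\mathcal H_\beta=\bigcup_{0<\tau\leq\tau_1}\mathcal A_\beta^\tau$. The proof of Lemma~\ref{lem_moduli} applies to $\mathcal H_\beta$ and gives \eqref{equ_stokes} with two more boundary terms, at $\tau=0$ and $\tau=\tau_1$. Take $R=P_\beta$ and sum over $\beta$. Since $\partial P=\bw P$, we find that $\langle\mathcal A^{\tau},\lambda_0\lambda_1\rangle$ equals \eqref{equ_nodal} for every generic $\tau$.

Finally, let $\tau\to\infty$. A sequence of annuli of Maslov index $k$ subconverges to a cyclic chain of Floer strips, possibly with bubbles. The lifted boundary loops converge boundedly and almost everywhere to a step function, which jumps at the limiting positions of the strips and of the disk bubbles. The limit of the averages is an affine function of these positions. Each nonconstant strip has index at least one and each bubble has index at least two. So there are fewer than $k$ positions, unless the limit consists of $k$ strips $v_1,\dots,v_k$ of index one and nothing else. Therefore a generic translate of $P_\beta$ meets only such limits, transversally, at positions $0<s_1<\dots<s_k<1$. If $v_i$ has class $\beta_i$, then the limit of the averages is
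\begin{equation}\label{equ_simplex}
\sum_i(\tfrac12-s_i)\,(\bar\beta_i^0,-\bar\beta_i^1).
\end{equation}
For large $\tau$, gluing parametrizes the annuli near such a limit by $(s_1,\dots,s_k)$, and their averages are uniformly close to \eqref{equ_simplex}.

Let $p$ be the initial point of $v_1$. The chart $(s_1,\dots,s_k)$ has the orientation sign $(-1)^{|p|}\prod\operatorname{sgn}(v_i)$, up to a sign depending only on $n$ and $k$. Indeed, the orientation of annuli and the one obtained by closing up strips from $p$ to $p$ are both compatible with gluing on disks and spheres. On the constant annulus at $p$ they differ by the local intersection sign. This is the supertrace sign in the Cardy relation \cite{Abo10}.

It follows that \eqref{equ_nodal} is the intersection number of any generic translate of $P$ with the signed sum of the simplices \eqref{equ_simplex}. Average this number over all translations. The result depends on $P$ only through $IP$, so only $k=2n$ contributes. The simplex \eqref{equ_simplex} then has signed volume $\pm\det(\bar\beta_1,\dots,\bar\beta_{2n})/(2n)!$. The average is therefore $\pm(\lambda_0\lambda_1)(\Theta)/(2n)!$, which proves (2).
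\end{proof}

\section{Correspondences between disk potentials}\label{sec_corr}

Here we apply Proposition~\ref{prop_cardy} to oscillatory integrals and prove Theorem~\ref{thmC}.

\subsection{Oscillatory integrals and Chern characters}

Let $q$ be a character of $H_2(Z;\Z)$ that is trivial on the image of $H_2(L;\Z)$ for each torus $L$ under consideration. The characters of $\Pi_L$ extending $q$ form a copy $T_L$ of $(\C^*)^n$, on which $W_L$ is a regular function $W_{L,q}$. We usually omit $q$. Put
$$
Y_{L,t}\coloneqq W_L^{-1}(t),\qquad H_L^\pm\coloneqq H_n(T_L,\{\pm\operatorname{Re}W_L\gg0\};\C).
$$
The map $W_L$ is a locally trivial fibration outside a finite subset of $\C$. So a class in $H_L^\pm$ is represented by a semialgebraic chain $\Gamma$ which, outside a compact set, is swept out by compact $d$-cycles $\Gamma_t\subset Y_{L,t}$ with $\pm t\gg0$. The classes $[\Gamma_t]$ fill the kernel of $H_d(Y_{L,t})\to H_d(T_L)$. For $\hbar>0$, integration by parts shows that
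$$
\lambda_\Gamma(\beta)\coloneqq\int_\Gamma z^\beta e^{\mp W_L/\hbar}\,\Omega
$$
is a $(\pm\hbar)$-solution. For $t\gg0$ and $\delta\in H_d(Y_{L,t})$, let $U\delta\in H_L^-$ be the sweep of $\delta$ along a path that comes from $-\infty$, goes once around the circle of radius $t$, and returns to $-\infty$.

For a pair $(L_0,L_1)$, put $S=T_{L_0}\times T_{L_1}$ and $F=W_{L_0}-W_{L_1}$, and assume $F\neq0$. By \eqref{equ_MF}, the two parts of $D$ are square matrices $D_0,D_1$ with $D_1D_0=F$. The sheaf $V\coloneqq\operatorname{coker}D_0$ is locally free at the regular points of $F^{-1}(0)$. The map $D_0$ defines a class $[D_0]$ in the topological K-theory of $(S,\{F\neq0\})$. For $\Gamma\in H_{L_0}^+$ and $\Gamma'\in H_{L_1}^-$, set
$$
\chi(\Gamma,\Gamma')\coloneqq\langle\ch_n[D_0],\Gamma\times\Gamma'\rangle,\qquad\Gamma\times\Gamma'\in H_{2n}(S,\{\operatorname{Re}F>0\}).
$$
A general treatment of such topological Chern characters is given in \cite{Sho26}.

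\begin{lemma}\label{lem_index}
The following hold.
\begin{enumerate}
\item $(\lambda_\Gamma\lambda_{\Gamma'})(\Theta)=\kappa_n\hbar^n\chi(\Gamma,\Gamma')$, where $\kappa_n\neq0$ depends only on $n$.
\item $\chi(\Gamma,U\delta)=\pm\langle\ch_d(V),\Gamma_t\times\delta\rangle$ for $t\gg0$ and $\delta\in H_d(Y_{L_1,t})$.
\item If $L_1$ is a small Hamiltonian perturbation of $L_0$, then $\pm\chi$ is the intersection pairing of $T_{L_0}=T_{L_1}$. In particular, $\chi(\Gamma,U\delta)=\pm\Gamma_t\cdot\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\vartheta=\tr\bigl(D_1dD_0(dD_1dD_0)^{n-1}\bigr)$, so that $\str(dD)^{2n}=\pm2\,d\vartheta$. From $D_1=FD_0^{-1}$ we get $\vartheta=\pm F^n\eta$, where $\eta=\tr(D_0^{-1}dD_0)^{2n-1}$ is closed. Hence $F\,d\vartheta=n\,dF\wedge\vartheta$. The entire function
$$
g(F)=nF^{-n}\int_0^Fe^{-x/\hbar}x^{n-1}dx
$$
therefore satisfies $d(g(F)\vartheta)=e^{-F/\hbar}d\vartheta$. Truncate $\Gamma\times\Gamma'$ far out. On its boundary, $g(F)\vartheta=\pm n!\,\hbar^n\eta$ up to an exponentially small error. The integral of $\eta$ over this boundary is a fixed nonzero multiple of $\chi(\Gamma,\Gamma')$. Now apply Stokes' theorem.

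(2) The chain $\Gamma\times U\delta$ meets $F^{-1}(0)$ transversally, at regular points, along $\Gamma_t\times\delta$. There $[D_0]$ is the direct image of $V$ from a hypersurface with trivial normal bundle. So $\ch_n[D_0]$ is the product of the Thom class and $\ch_{n-1}(V)$.

(3) Grade the generators by Morse index. Then $D=\sum_{k\geq0}\partial_k$, where $\partial_k$ has degree $1-2k$, and $\partial_0$ computes the cohomology of $L_0$ with coefficients in the quotient of the two local systems \cite{Oh96}. Thus $\partial_0$ is quasi-isomorphic to the Koszul complex of the diagonal of $S$. For $0\leq\epsilon\leq1$, put $D^\epsilon=\sum\epsilon^k\partial_k$. Then $(D^\epsilon)^2=\epsilon F$, and
$$
(D^\epsilon+r(D^\epsilon)^*)^2=\epsilon(F+r^2\bar F)+r\bigl(D^\epsilon(D^\epsilon)^*+(D^\epsilon)^*D^\epsilon\bigr).
$$
On $\{\operatorname{Re}F>0\}$, this operator is invertible for $\epsilon>0$ and $r\geq0$. It is also invertible there for $(\epsilon,r)=(0,1)$, because $F$ vanishes on the diagonal. Hence, relative to $\{\operatorname{Re}F>0\}$, the class $[D_0]$ is that of the Koszul complex, whose $\ch_n$ is the class of the diagonal up to sign.
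\end{proof}

\subsection{Comparison with the toric fiber}

Let $L$ be a monotone torus in $Z$. We apply the above to $\mathcal L_0=\{L,K\}$ and $\mathcal L_1=\{L',K'\}$, where $L',K'$ are small generic Hamiltonian perturbations. We identify $T_{L'}=T_L$ and $T_{K'}=T_K$. Let $V_{LK}$ and $V_{KL}$ be the sheaves $V$ of the pairs $(L,K')$ and $(K,L')$.

We need two facts about $W_K$. Its Newton polytope is reflexive and has unimodular simplices as facets, so $W_K$ is nondegenerate at infinity for every $q$. First, $H_K^+$ and $H_K^-$ are perfectly paired by intersection, and their dimension is the normalized volume of the polytope, which is $\dim H^*(Z;\C)$; see \cite[Section 3]{Iri09}. Second, for general $t$, the forms of the first kind on $Y_{K,t}$ are the multiples of $\varpi_K$, since the origin is the only interior lattice point \cite{Kho78}.

\begin{theorem}[Theorem~\ref{thmC}]\label{thm_corr}
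The map $H_2(L;\Z)\to H_2(Z;\Z)$ is zero. For every character $q$, the Newton polytope of $W_{L,q}$ contains the origin in its interior. For every $q$ and all sufficiently large real $t$, the restrictions of $V_{LK}$ and $V_{KL}$ to the product of $Y_{L,t}$ and $Y_{K,t}$ satisfy
$$
V_{LK}(\varpi_K)=\pm\varpi_L,\qquad V_{KL}(\varpi_L)=\pm\varpi_K .
$$
\end{theorem}

\begin{proof}
At first, let $q$ be any character that is trivial on the image of $H_2(L;\Z)$.

\emph{Step 1: transfer of cycles.} By Proposition~\ref{prop_cardy} and Lemma~\ref{lem_index}(1), for each of the four pairs, $\chi(\Gamma,\Gamma')$ is the same nonzero multiple of $\hbar^{-n}\int_Z\cl(\lambda_\Gamma)\cup\cl(\lambda_{\Gamma'})$. For $(K,K')$ this pairing is perfect, by Lemma~\ref{lem_index}(3). So $\Gamma\mapsto\cl(\lambda_\Gamma)$ is injective on $H_K^+$, and hence is an isomorphism onto $H^*(Z;\C)$. Define $\psi\colon H_L^+\to H_K^+$ by $\cl(\lambda_{\psi\Gamma})=\cl(\lambda_\Gamma)$. Then
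\begin{equation}\label{equ_transfer}
\chi(\Gamma,\Gamma')=\chi(\psi\Gamma,\Gamma')\quad\text{for all }\Gamma'\in H_{K'}^-\text{ and all }\Gamma'\in H_{L'}^- .
\end{equation}
We use the case of $L'$ only after Step 2, when $W_L$ is known to be nonconstant. The case of $K'$ characterizes $\psi$, so $\psi$ does not depend on $\hbar$. Proposition~\ref{prop_cardy}(1) now gives
\begin{equation}\label{equ_laplace}
\int_\Gamma e^{-W_L/\hbar}\,\Omega=\int_{\psi\Gamma}e^{-W_K/\hbar}\,\Omega\quad\text{for all }\hbar>0 .
\end{equation}

\emph{Step 2: the Newton polytope.} Let $\Gamma$ be a compact real torus in $T_L$. The left side of \eqref{equ_laplace} tends to $\pm(2\pi i)^n$ as $\hbar\to\infty$. So $\psi\Gamma\neq0$, and $\chi(\Gamma,\Gamma')\neq0$ for some $\Gamma'\in H_{K'}^-$.

Suppose that the origin is not interior to the Newton polytope. In suitable coordinates, $W_L$ then extends to $\overline T_L=\C\times(\C^*)^{n-1}$. Extend $V_{LK}$ to a coherent sheaf on the zero locus of $F$ in $\overline T_L\times T_K$. Its Chern character with supports extends $\ch[D_0]$. Since $\Gamma$ bounds in $\overline T_L$, we get $\chi(\Gamma,\Gamma')=0$, a contradiction.

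Taking $q=1$, we see that the $\bar\beta$ with $n_\beta\neq0$ span $H_1(L;\Q)$. If $n_\beta\neq0$ and $\bar\beta\neq0$, then $\ev\colon\mathcal M_1(\beta)\to L$ is surjective on rational $H_1$. A loop in $\mathcal M_1(\beta)$ with image $\gamma$ sweeps out a solid torus in $Z$ whose boundary has class $\pm\gamma\wedge\bar\beta\in H_2(L)$. These classes span $H_2(L;\Q)$, and $H_2(Z;\Z)$ is torsion free. So $H_2(L;\Z)\to H_2(Z;\Z)$ vanishes, and our condition on $q$ is vacuous. By Lemma~\ref{lem_firstkind}, $\varpi_L$ is of the first kind for $t\gg0$.

\emph{Step 3: periods.} For $\Gamma\in H_L^+$ and $t\geq t_0\gg0$, we claim that
\begin{equation}\label{equ_period}
\int_{\Gamma_t}\varpi_L=\int_{(\psi\Gamma)_t}\varpi_K .
\end{equation}
The difference $\phi(t)$ is real analytic and of polynomial growth. By \eqref{equ_laplace}, the Laplace transform $\int_{t_0}^\infty e^{-xt}\phi(t)\,dt$ is a difference of integrals of $e^{-xW}\Omega$ over compact chains. So it is an entire function of $x$ of exponential type. By the Paley--Wiener theorem, $\phi$ has compact support. Hence $\phi=0$.

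\emph{Step 4: volume forms.} We use two facts from mixed Hodge theory. Let $\varpi$ be of the first kind on $Y=Y_{L,t}$ or $Y_{K,t}$. First, its class restricts to zero on the boundary of a compactification, which has dimension less than $d$. So it comes from $H_c^d(Y)$, and it is Poincar\'e dual to a compact cycle $\delta(\varpi)\in H_d(Y;\C)$. Second, if its periods over all the $\Gamma_t$ vanish, then $\varpi=0$. Indeed, its class in $H^d(Y)$ then comes from the ambient torus, whose $H^d$ is pure of weight $2d>d$. So the class vanishes, and logarithmic forms inject into cohomology.

Apply \eqref{equ_transfer} with $\Gamma'=U\delta(\varpi_K)$. By Lemma~\ref{lem_index}(2), (3) and \eqref{equ_period},
$$
\int_{\Gamma_t}V_{LK}(\varpi_K)=\pm\int_{(\psi\Gamma)_t}\varpi_K=\pm\int_{\Gamma_t}\varpi_L ,
$$
with signs independent of $\Gamma$. Hence $V_{LK}(\varpi_K)=\pm\varpi_L$. Next, $V_{KL}(\varpi_L)$ is of the first kind, so it equals $b\,\varpi_K$ for some $b\in\C$. Applying \eqref{equ_transfer} with $\Gamma'=U\delta(\varpi_L)$ gives
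$$
\int_{\Gamma_t}\varpi_L=\pm\int_{(\psi\Gamma)_t}V_{KL}(\varpi_L)=\pm b\int_{\Gamma_t}\varpi_L .
$$
Some period on the left is nonzero, so $b=\pm1$.
\end{proof}

\section{Specialization of correspondences and integrality of polytopes}\label{sec_special}

It remains to deduce Theorem~\ref{thm_polytope} from Theorem~\ref{thm_corr}. This part of the argument concerns only one-parameter families of Laurent polynomials.

Let $f=\sum c_{\nu,k}x^\nu\tau^k$ be a Laurent polynomial in $x_1,\dots,x_n$ and a parameter $\tau$. We assume that its Newton polytope with respect to $x$ contains the origin in its interior. Put
$$
\Delta_f\coloneqq\{m\in\R^n\mid\langle m,\nu\rangle+k\geq0\text{ whenever }c_{\nu,k}\neq0\},
$$
and let $Y_f$ be the hypersurface $f=t$ over the field $\C(\tau,t)$. Let $g(y,\tau)$ be a second polynomial of this kind.

\begin{definition}
We call $f$ and $g$ \emph{linked} if there are classes $V\in\mathrm K_0(Y_f\times Y_g)$ and $V'\in\mathrm K_0(Y_g\times Y_f)$ with $V(\varpi_g)=\pm\varpi_f$ and $V'(\varpi_f)=\pm\varpi_g$.
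\end{definition}

\begin{proposition}\label{prop_linked}
If $f$ and $g$ are linked, then $\dim\Delta_f=\dim\Delta_g$. If both polytopes are points, then one lies in $\Z^n$ if and only if the other does.
\end{proposition}

\begin{proof}
The function field of $Y_f$ is $\C(x,\tau)$. The components $C_j$ in \eqref{equ_action} give finite extensions $E_j$ of this field, in which $f(x,\tau)=g(y,\tau)$. Multiplying $V(\varpi_g)=\pm\varpi_f$ by $d\log\tau\wedge dt$, we get
\begin{equation}\label{equ_trace}
\sum c_j\Tr_{E_j/\C(x,\tau)}(d\log\tau\wedge\Omega_y)=\pm\,d\log\tau\wedge\Omega_x .
\end{equation}

\emph{Step 1: dimensions.} Suppose that $\Delta_f$ is nonempty, of dimension $e$. Choose a rational point $m_0$ of its relative interior and a rational basis $m_1,\dots,m_e$ of its direction space. Let $v$ be the monomial valuation of $\C(x,\tau)$, with values in the lexicographically ordered group $\Q^{e+1}$, given by
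$$
v(x^\nu\tau^k)=(\langle m_0,\nu\rangle+k,\langle m_1,\nu\rangle,\dots,\langle m_e,\nu\rangle).
$$
Then $v(f)\geq0$, and the right side of \eqref{equ_trace} has nonzero iterated residue along $v$. So $d\log\tau\wedge\Omega_y$ has nonzero residue along an extension $w$ of $v$ to some $E_j$. Write $w(y^\nu)=(\langle m_i',\nu\rangle)_{0\leq i\leq e}$. By Lemma~\ref{lem_residue}, the vectors $m_1',\dots,m_e'$ are linearly independent, and every monomial of $g$ has value at least $w(g)=v(f)\geq0$. Hence $m_0'+\sum\epsilon_im_i'\in\Delta_g$ whenever $1\gg\epsilon_1\gg\dots\gg\epsilon_e>0$. So $\dim\Delta_g\geq e$, and equality follows by symmetry.

\emph{Step 2: a model with a free action.} By symmetry, it remains to exclude the case where $\Delta_f$ is a lattice point and $\Delta_g=\{m'\}$ has order $l>1$ modulo $\Z^n$. Multiplying the $x_i$ by powers of $\tau$, we may assume $\Delta_f=\{0\}$. Put $\tau=s^l$ and substitute $y_i\mapsto s^{lm_i'}y_i$. Now $f$ and $g$ are polynomials in $s$, both polytopes are $\{0\}$, and \eqref{equ_trace} holds with $s$ in place of $\tau$. Because the polytopes are points, the values $f_0,g_0$ at $s=0$ have the origin in the interior of their Newton polytopes. The group $\mu_l$ acts by
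$$
(s,x_i,y_i)\mapsto(\zeta s,\ x_i,\ \zeta^{-lm_i'}y_i).
$$
It preserves $f$ and $g$, and it acts freely on the torus with coordinates $y$.

Let $\mathcal Y$ be the scheme $\{f=g=t\}$ over $\C(t)[s]_{(s)}$. It is smooth over this ring, with special fiber $Y_0\times Y_0'$, where $Y_0=\{f_0=t\}$ and $Y_0'=\{g_0=t\}$. The quotient $\mathcal Y/\mu_l$ is regular. Its generic fiber is $Y_f\times Y_g$, and its reduced special fiber is $Y_0\times Y''$, where $\pi\colon Y_0'\to Y''$ is the quotient by $\mu_l$. Extend $V$ and $V'$ to classes in $\mathrm K_0(\mathcal Y/\mu_l)$. Let $\overline V,\overline V{}'$ be their restrictions to $Y_0\times Y''$, and let $V_0,V_0'$ be the pullbacks to $Y_0\times Y_0'$.

\emph{Step 3: specialization.} We claim that
\begin{equation}\label{equ_special}
V_0(\varpi_{g_0})=\pm\varpi_{f_0},\qquad V_0'(\varpi_{f_0})=\pm\varpi_{g_0}.
\end{equation}
Take the residue of \eqref{equ_trace} along the divisor $s=0$ of $\C(x,s)$. The left side becomes a sum over the valuations $w$ of the fields $E_j$ above this divisor. Suppose that $w$ gives a nonzero term. Since $w(g)=w(f)=0$, Lemma~\ref{lem_residue} shows that $w(y)/w(s)$ lies in the polytope of $g$. So $w(y)=0$, which means that $w$ has a center on $\mathcal Y$. For every $w$ with $w(y)=0$, the residue of $d\log s\wedge\Omega_y$ is $w(s)\Omega_y$. These valuations, with multiplicities $c_jw(s)$, give the part of the specialization of $\sum c_j[C_j]$ that dominates $Y_0$. This specialization represents $\ch_d(V_0)$ by \cite[Section 20.3]{Ful98}. That proves the first identity in \eqref{equ_special}. The second follows by exchanging $f$ and $g$, which play symmetric roles over $\C(s)$.

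\emph{Step 4: integrality.} The form $\varpi_{g_0}$ is invariant under $\mu_l$, so it equals $\pi^*\varpi''$ for a form $\varpi''$ on $Y''$. By Lemma~\ref{lem_firstkind}, the forms $\varpi_{f_0}$, $\varpi_{g_0}$ and hence $\varpi''$ are of the first kind. Since $\pi$ has degree $l$, the projection formula turns \eqref{equ_special} into
\begin{equation}\label{equ_eigen}
\overline V(\varpi'')=\pm\tfrac1l\,\varpi_{f_0},\qquad\overline V{}'(\varpi_{f_0})=\pm\varpi'' .
\end{equation}
Specialize $t$ to a general complex number. Choose smooth projective compactifications of $Y_0$ and $Y''$, and extend $\overline V$ and $\overline V{}'$ to algebraic K-classes on their product. As kernels, these classes define homomorphisms in both directions between the topological K-groups of the compactifications. By the Riemann--Roch theorem, a kernel $\mathcal V$ acts on complex cohomology by
$$
a\mapsto\mathrm{pr}_{1*}\bigl(\ch(\mathcal V)\cup\mathrm{pr}_2^*(a\cup\mathrm{td})\bigr).
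$$
If $a$ has type $(d,0)$, then $a\cup\mathrm{td}=a$, and the term with $\ch_j$ has type $(j,j-d)$. Only $j=d$ survives, so the action on $H^{d,0}$ is \eqref{equ_action}. By \eqref{equ_eigen}, the composite of the two homomorphisms has eigenvalue $\pm1/l$. But it is an endomorphism of a finitely generated abelian group, so its eigenvalues are algebraic integers. This contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_polytope}]
By Theorem~\ref{thm_corr}, the class $c$ has integral lifts $c_L\in H^2(Z,L;\Z)$ and $c_K\in H^2(Z,K;\Z)$. Choose a general character $z_L$ of $\Pi_L$, and a character $z_K$ of $\Pi_K$ with the same restriction $q_0$ to $H_2(Z;\Z)$. Set
$$
f(x,\tau)\coloneqq\sum_{\beta\in\Pi_L}n_\beta\,z_L(\beta)\,x^{\bar\beta}\,\tau^{c_L(\beta)},
$$
and define $g$ from $K$ in the same way. These are the two potentials along the family $q=q_0\tau^c$. Since $z_L$ is general, no terms cancel. Thus $\Delta_L(c)=c_L+\Delta_f$ and $\Delta_K(c)=c_K+\Delta_g$, compatibly with the lattices.

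The Floer differentials have entries in $\Z[\Pi]$. Hence $V_{LK}$ and $V_{KL}$ restrict to vector bundles on the product of $Y_f$ and $Y_g$ over $\C(\tau,t)$. The identities of Theorem~\ref{thm_corr} hold for every $\tau\in\C^*$ and all sufficiently large real $t$. These pairs $(\tau,t)$ are Zariski dense, so the identities hold over $\C(\tau,t)$. Therefore $f$ and $g$ are linked, and Proposition~\ref{prop_linked} applies.
\end{proof}

This completes the proof of Theorem~\ref{thm_main}.

\end{document}
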